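\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}
\setlist[enumerate]{leftmargin=*,label=\rm(\alph*)}
\newcommand{\ku}{\Bbbk}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\ta}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bA}{\mathbf A}
\newcommand{\qt}{\widetilde q}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ot}{\otimes}
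\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Nichols algebras over abelian groups]{Nichols algebras of finite GK-dimension over abelian groups and Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the Nichols algebra of a finite-dimensional Yetter--Drinfeld module over an abelian group has finite Gelfand--Kirillov dimension, in characteristic zero and with no restriction on the indecomposable summands. Apart from eight exceptional braidings, the answer is given in terms of finite-dimensional Lie superalgebras, their simple modules and Heckenberger's list. For sums of blocks and points, it corrects the classification of Andruskiewitsch, Angiono and Heckenberger: blocks can be joined to each other along any Dynkin diagram of finite type. We also find which of the non-diagonal Nichols algebras are domains.
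\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Antecedents}
The positive parts of quantized enveloping algebras are Nichols algebras. The lifting method \cite{AS} makes Nichols algebras the first objects to be understood in the study of pointed Hopf algebras of finite Gelfand--Kirillov dimension. Let $\ku$ be an algebraically closed field of characteristic zero and $\Gamma$ an abelian group. The following problem was posed in \cite{AAH}.

\begin{question}\label{q:main}
For which finite-dimensional Yetter--Drinfeld modules $V$ over $\Gamma$ is $\GK\B(V)$ finite?
\end{question}

For $V$ of diagonal type the answer is Heckenberger's list \cite{H}. This was a hypothesis in \cite{AAH} and is now a theorem of Angiono and Garc\'ia Iglesias \cite{AG}. The main theorem of \cite{AAH} concerns sums of blocks and points. The remaining braidings, called pale, were studied in dimension $3$ in \cite{AAH} and in dimension $4$ in \cite{AAM}. The general problem is recorded as open in \cite{AHV}.

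We answer Question \ref{q:main} in every dimension. The answer contains infinite families of sums of blocks and points that are excluded in \cite{AAH}. Numbered references to that work follow its arXiv version.

\subsection{Points, blocks and pale blocks}
Replace $\Gamma$ by the subgroup generated by the support of $V$, and decompose $V=\bigoplus_{i\in I}V_i$ into indecomposable Yetter--Drinfeld modules. Each $V_i$ is homogeneous, say of degree $g_i$. There are $q_{ij}\in\ku^\times$ and commuting nilpotent operators $N_i$ on $V$, preserving every $V_j$, such that
\begin{equation}\label{eq:datum}
c(x\ot y)=q_{ij}\exp(N_i)\,y\ot x,\qquad x\in V_i,\ y\in V_j.
\end{equation}
Conversely, every such \emph{datum} is realized over $\Z^I$, whose canonical basis we denote by $(\al_i)$. Put
\[
\qt_{ij}=q_{ij}q_{ji},\qquad T_{ij}=N_j\ot1+1\ot N_i\in\operatorname{End}(V_i\ot V_j).
\]
We join two vertices $i\ne j$ if $\qt_{ij}\neq1$ or $T_{ij}\ne0$. The Nichols algebra $\B(V)$ is the braided tensor product of those of the connected components.

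A vertex $i$ is a \emph{point} if $\dim V_i=1$, and is \emph{thick} otherwise. A thick vertex is a \emph{block} if $N_i|_{V_i}\neq0$, and is \emph{pale} otherwise. Write $\ku[\ep]$ for the dual numbers. We begin with a family of examples.

\begin{theorem}\label{th:takiff}
Let $(b_{ij})$ be the symmetrized Cartan matrix of a semisimple Lie algebra with positive roots $\Phi^+$. Let $V_j=\ku[\ep]$ for all $j$, and let $g_i$ act on $V_j$ by $1+b_{ij}\ep$. Then $\GK\B(V)=2|\Phi^+|$.
\end{theorem}

In type $A_2$ we get two Jordan blocks, joined to each other, with $\GK\B(V)=6$. This contradicts Theorem 6.1 of \cite{AAH}, and hence its main Theorem 1.10. A short and elementary proof of the finiteness is given in \S\ref{ss:twoblocks}.

\subsection{The main result}
A vertex $i$ is \emph{classical} if $q_{ii}=\pm1$ and $\qt_{ij}=1$ for all $j\neq i$. It is then \emph{even} if $q_{ii}=1$ and \emph{odd} if $q_{ii}=-1$. We call $V$ \emph{classical} if all its vertices are classical, and \emph{weak} if all its thick vertices are.

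\subsubsection{Weak interaction}
Let $V$ be weak. A thick vertex $i$ is \emph{short} if $N_jN_k=0$ on $V_i$ for all $j,k\in I$, and \emph{long} otherwise. We attach three objects to $V$.

\smallskip
\emph{The Lie superalgebra $\s$.} Let $W$ be the sum of the short $V_i$, let $Z=\sum_jN_jW$ and $U=W/Z$. Let $\ta$ have a basis $(h_j)_{j\in I}$ dual to $(\al_j)$. Place $U_i$ in degree $\al_i$ and $Z_i^*$ in degree $-\al_i$, both with the parity of $i$. Then $\s$ is the $\Z^I$-graded Lie superalgebra generated by $Z^*\oplus\ta\oplus U$, in which $\ta$ acts through the grading,
\[
[u,\zeta]=\sum_j\zeta(N_ju)\,h_j\qquad(u\in U,\ \zeta\in Z^*),
\]
and no non-zero graded ideal meets $Z^*\oplus\ta\oplus U$ trivially. For a point $k$, let $L_k$ be the simple graded $\s$-module generated by an even vector of lowest weight $\al_k$.

\smallskip
\emph{The diagram $\D$.} Replace each point $k$ by one \emph{copy} for each vector $v$ in a homogeneous basis of $L_k$, and label this copy by $(-1)^{|v|}q_{kk}$. Between a copy of $k$ and a different copy of $l$ we put the scalar $\qt_{kl}$, where $\qt_{kk}=q_{kk}^2$. The copies of the non-classical points form a generalized Dynkin diagram $\D$. We write $\B(\D)$ for a Nichols algebra of diagonal type with this diagram.

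\smallskip
\emph{The matrix $\mathbf S$.} A point $a$ is \emph{active} if $N_aN_b\ne0$ for some point $b$. Such pairs $a,b$ generate an equivalence relation on the active points. Suppose that, for each active $a$, the operator $N_a$ is non-zero on exactly one long vertex and has rank two there. Commuting nilpotent operators on a plane are proportional. So on each class $S$ we can write $N_aN_b=(a,b)E_S$, with a single operator $E_S$ of rank one. Put $(a,b)=0$ for points in different classes. Let $\mathbf S$ be the symmetric matrix indexed by the copies of the active points, with entry $(a,b)$ at a copy of $a$ and a copy of $b$. A copy with label $1$ is taken as an \emph{odd} index, and one with label $-1$ as an even index. Let $\g(\mathbf S)$ be the corresponding contragredient Lie superalgebra.

\begin{theorem}\label{th:weak}
Let $V$ be weak. Then $\GK\B(V)<\infty$ if and only if the following conditions hold.
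\begin{enumerate}
\item $\s$ and all the $L_k$ are finite-dimensional.
\item $\D$ has a finite root system.
\item If $i$ is long, then $i$ is odd, $N_i=0$, and $N_j|_{V_i}=0$ unless $j$ is a classical point.
\item For each active point $a$, the operator $N_a$ is non-zero on exactly one long vertex and has rank two there; and $\dim\g(\mathbf S)<\infty$.
\end{enumerate}
\end{theorem}

The value of $\GK\B(V)$ is given in \eqref{eq:gk}. The condition on $\s$ can be made explicit.

\begin{prop}\label{pr:explicit}
In Theorem \ref{th:weak}, the condition $\dim\s<\infty$ can be replaced by the following three.
\begin{enumerate}[label=\rm(\roman*)]
\item As a module over the $N_j$ with $j$ short, $W$ is a direct sum of homogeneous indecomposables $W_m$ of dimension at most $2$. Write $N_m$ for the operator of the vertex containing $W_m$. If $\dim W_m=2$, identify $W_m=\ku[\ep]$ and write $N_l|_{W_m}=a_{ml}\ep$.
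\item The matrix $\bA=(a_{ml})$, indexed by the two-dimensional summands, has no zero rows, and $\dim\g(\bA)<\infty$.
\item If $\dim W_l=1$, the simple $\g(\bA)$-module with lowest weight $(a_{ml})_m$ is finite-dimensional.
\end{enumerate}
\end{prop}

The finite-dimensional contragredient Lie superalgebras that occur here are classified in \cite{K,HoS}. We do not tabulate the lowest weights for which $L_k$ is finite-dimensional. For a basic classical $\s$ they are in \cite[\S5.2]{K}, and in general the condition is decided by a finite computation (Remark \ref{rem:decide}).

\subsubsection{Mild interaction}
Consider the data with $V_1=\ku[\ep]$, a point $2$ and possibly a point $3$, such that
\begin{equation}\label{eq:mild}
q_{11}=q_{22}=\qt_{12}=-1,\quad \qt_{13}=1,\quad q_{33}=\qt_{23}=\pm1,\quad N_j|_{V_1}=\lambda_j\ep.
\end{equation}
The vector $\lambda=(\lambda_j)$ matters only up to a non-zero scalar.

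\begin{theorem}\label{th:mild}
Let $V$ be connected and not weak. Then $\GK\B(V)<\infty$ if and only if $V$ is one of the eight data \eqref{eq:mild} in Table \ref{tab}.
\end{theorem}

\begin{table}[ht]
\caption{The exceptional braidings}\label{tab}
\begin{tabular}{|c|c|c|c|}
\hline
vertex $3$ & $1$ is a block & \multicolumn{2}{c|}{$1$ is pale}\\ \hline
absent & $(1,-1)$: $\mathfrak C_1$ & \multicolumn{2}{c|}{$(0,1)$: $\mathfrak E_\star$}\\ \hline
$q_{33}=-1$ & $(1,-1,0)$: $\mathfrak C_2$ & $(0,1,-1)$ & $(0,0,1)$\\ \hline
$q_{33}=1$ & $(1,-1,-1)$ & $(0,1,-1)$ & $(0,0,1)$: $\mathfrak E_{\star,\infty}$\\ \hline
\end{tabular}
\end{table}

The named entries come from \cite{AAH,AAM}. The other four are absent from the classifications stated there.

\subsubsection{Sums of blocks and points}
Suppose that every thick vertex $i$ is a block of dimension $2$ with $q_{ii}=\pm1$. This is the class of \cite[Theorem 1.10]{AAH}. Write $N_j|_{V_i}=a_{ij}\ep$, normalized by $a_{ii}=2$. The ghost of \cite{AAH} is $-a_{ij}$ if $q_{ii}=1$, and $-a_{ij}/2$ if $q_{ii}=-1$.

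\begin{coro}\label{co:blocks}
Let $V$ be a connected sum of blocks and points, with at least one block. Then $\GK\B(V)<\infty$ if and only if either $V$ is one of the three data in Table \ref{tab} where $1$ is a block, or $V$ is weak and:
\begin{enumerate}
\item the matrix $(a_{ij})$ indexed by the blocks is the Cartan matrix of a direct sum $\s$ of simple Lie algebras and superalgebras $\mathfrak{osp}(1|2n)$, the odd blocks being the odd simple roots;
\item all ghosts between blocks and points lie in $\N_0$;
\item $\D$ has a finite root system.
\end{enumerate}
In the weak case, $\GK\B(V)$ is the sum of $\GK\B(\D)$, twice the number of positive even roots of $\s$, and the number of copies with label $1$.
\end{coro}

The weak examples of \cite{AAH} have $\s$ equal to a sum of copies of $\mathfrak{sl}_2$ and $\mathfrak{osp}(1|2)$. One example with a single block is also missing there. Join a Jordan block with ghost $1$ to a point labelled $-1$, and join this point by an edge $\omega$ to a point labelled $-\omega$, where $\omega$ has order $3$. The resulting $\D$ is in \cite[Table 2]{H}.

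\subsubsection{Organization and scheme of the proof}
Section \ref{s:prel} collects the results that we quote. In Section \ref{s:deg} we obtain examples as limits of braidings of diagonal type. In Section \ref{s:classical} we attach a Lie superalgebra $\n$ to each classical $V$, and show that $\B(V)$ and $U(\n)$ have the same Hilbert series. Section \ref{s:lie} studies when $\dim\n<\infty$. Theorems \ref{th:weak} and \ref{th:mild} are proved in Sections \ref{s:weak} and \ref{s:mild}.

\subsubsection{About the proofs}
The techniques of filtration and splitting are taken from \cite{AAH}. Of the classification results there we use only those on a single block and on dimension $3$; they do not depend on \S\S5--7 of that work. The idea of viewing Jordanian quantum groups as limits of standard ones goes back to \cite{AKS}. The comparison of $\B(V)$ with $U(\n)$ is modelled on the treatment of generalized Kac--Moody algebras in \cite{EK}, and rests on \v Severa's quantization \cite{S}. Lie algebras were observed earlier in the doubles of the Jordan plane and of the Laistrygonian algebras \cite{ADP,AB}.

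\subsection{Applications}
The following replaces \cite[Theorem 1.11]{AAH}.

\begin{coro}\label{co:domain}
Let $V$ be connected and not of diagonal type. Then $\B(V)$ is a domain of finite $\GK$ if and only if all vertices are classical and even, and $V$ satisfies conditions {\rm(a)} and {\rm(b)} of Corollary \ref{co:blocks}, all thick vertices being blocks of dimension $2$. In this case $\s$ is a semisimple Lie algebra and $\GK\B(V)=2|\Phi^+|+\sum_k\dim L_k$.
\end{coro}

Thus every non-zero semisimple Lie algebra, together with any finite-dimensional module, gives such a domain.

\section{Preliminaries}\label{s:prel}

\subsection{Conventions}
Let $\fa$ be the abelian Lie algebra with formal basis $(N_j)_{j\in I}$. It acts on $V$. For $\gamma=\sum\gamma_j\al_j$, put $N_\gamma=\sum\gamma_jN_j$. All our algebras are $\Z^I$-graded.

Twisting by a $2$-cocycle on $\Z^I$ shows that the Hilbert series of $\B(V)$ depends on the $q_{ij}$ only through the $q_{ii}$ and $\qt_{ij}$. Finiteness of $\GK\B(V)$ passes to subquotients of $V$. If a summand of an auxiliary datum is decomposable, we split it into several vertices.

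\subsection{Diagonal type}
By \cite{AG}, a Nichols algebra of diagonal type and finite rank has finite $\GK$ if and only if its root system is finite. Inspection of the tables in \cite{H} gives the following properties of the diagrams with finite root system.
\begin{enumerate}[label=\rm(H\arabic*)]
\item A vertex labelled $1$ is isolated.
\item If $q\ne\pm1$, no edge $q^2$ joins vertices labelled $q$ and $-q$. If $q$ is not a root of unity, no edge $q^2$ joins two vertices labelled $q$.
\item There is no $4$-cycle, with or without chords, and no vertex has four neighbours.
\item Suppose that three pairwise non-adjacent vertices labelled $-1$ are joined to a fourth by edges $r,r,r^{\pm1}$. Then $r=-1$ and the fourth label is $-1$.
\end{enumerate}

\subsection{One block, and dimension three}
\begin{prop}\label{pr:small}
Assume that $\GK\B(V)<\infty$, and let $i$ be thick.
\begin{enumerate}
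\item If $i$ is a block, then $\dim V_i=2$ and $q_{ii}=\pm1$. If $i$ is pale, then $q_{ii}=-1$.
\item Let $j$ be a point with $\qt_{ij}\ne1$, and suppose that $N_i$ or $N_j$ is non-zero on $V_i$. Then $q_{ii}=q_{jj}=\qt_{ij}=-1$, and on $V_i$ either $N_i=0$ or $N_i+N_j=0$.
\end{enumerate}
\end{prop}

This is the content of \cite[Theorems 1.2, 4.1 and 8.3]{AAH}, applied to braided subspaces of $V$. For (a), note that a block of size $2$ plus a further eigenvector in $V_i$ has negative ghost.

\subsection{Filtrations, splitting and reflections}\label{ss:tools}
The filtration $(\fa^mV)_{m\ge0}$ of $V$ induces a filtration $F$ of $\B(V)$. The associated graded algebra $\gr\B(V)$ is a pre-Nichols algebra of diagonal type, cf.\ \cite[\S3.4]{AAH}. We call the diagram of its space of primitive elements the \emph{extended diagram} of $V$. The Nichols algebra of a space of primitive elements is a subquotient of $\gr\B(V)$. So if $\GK\B(V)<\infty$, the extended diagram satisfies (H1)--(H4).

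If $V=W\oplus X$, then by \cite[Proposition 8.6]{HS}
\begin{equation}\label{eq:split}
\B(V)\simeq\B(K^1)\#\B(W),\qquad K^1=\ad_c\B(W)(X),
\end{equation}
where $K^1$ is a Yetter--Drinfeld module over $\B(W)\#\ku\Gamma$.

\begin{lemma}\label{le:refl}
Assume that $\GK\B(V)<\infty$. Let $j$ be a point with $q_{jj}=-1$, such that $T_{ij}=0$ whenever $i\neq j$ and $\qt_{ij}=1$. Replace $\al_j$ by $-\al_j$, and $\al_i$ by $\al_i+\al_j$ whenever $\qt_{ij}\ne1$. Keep the spaces $V_i$, and extend $q$ and $N$ to the new degrees bimultiplicatively and linearly. The Nichols algebra of the new datum has finite $\GK$.
\end{lemma}

\begin{proof}
Write $\B(V)=K\#\B(V_j)$, and let $x_j$ span $V_j$. The braided monoidal equivalence $\Omega$ of \cite[Theorem 7.1]{HS} turns $K$ into a Hopf algebra over $\B(V_j^*)\#\ku\Gamma$, whose coaction is dual to the action of $\B(V_j)$. Since $\dim\B(V_j)=2$, the algebra $\Omega(K)\#\B(V_j^*)$ has polynomial growth. In it, $V_j^*$ and the elements of $K^1$ killed by $\ad_cx_j$ are primitive. The latter form the spaces $\ad_cx_j(V_i)\simeq V_i$ for $\qt_{ij}\ne1$, and $V_i$ for $\qt_{ij}=1$.
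\end{proof}

\section{Limits of braidings of diagonal type}\label{s:deg}

The dimension of $\B^n(V)$ is the rank of the quantum symmetrizer. If the braiding depends algebraically on a parameter $r$, this rank can only drop under specialization. So if $\GK\B(V)\le d$ for transcendental $r$, then the same holds for every value of $r$.

\subsection{Several blocks}\label{ss:twoblocks}
Let $(b_{ij})$ be as in Theorem \ref{th:takiff}. Let $g_i$ act on $V_j=\ku^2$ by $M^{b_{ij}}$, where $M=\left(\begin{smallmatrix}r&1\\0&r^{-1}\end{smallmatrix}\right)$. For transcendental $r$, the space $V_j$ has a basis $e_j^\pm$ with $g_ie_j^\pm=r^{\pm b_{ij}}e_j^\pm$. The square of the braiding is the identity on $e_i^+\ot e_j^-$. Hence $\B(V)$ is a braided tensor product of the positive parts of two quantum groups, and has $\GK$ equal to $2|\Phi^+|$.

At $r=1$ we get the datum of Theorem \ref{th:takiff}, which therefore satisfies $\GK\B(V)\le2|\Phi^+|$. Equality is a special case of Corollary \ref{co:blocks}.

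\begin{remark}
The argument in \cite[\S6.2]{AAH} uses the linear independence of $(\ad_cx_{3/2})^nx_2$ and $(\ad_cx_1)(\ad_cx_{3/2})^{n-1}x_{5/2}$. The skew derivations computed there show that these two elements are proportional.
\end{remark}

\subsection{The exceptional braidings}
\begin{prop}\label{pr:exc}
The data in Table \ref{tab} have Nichols algebras of finite $\GK$.
\end{prop}

\begin{proof}
The first row consists of subdata of the others. Let $(s_1,\dots,s_4)$ be one of
\[
(1,1,-1,-1),\qquad(1,-1,1,-1),\qquad(1,-1,-1,1),
\]
and take vectors $e_1,\dots,e_4$ with $(e_i,e_j)=s_i\delta_{ij}$. Consider
\[
a=e_1-e_2,\quad\gamma_2=e_2-e_3,\quad b=e_3-e_4,\quad\gamma_3=e_3+e_4\ \text{ or }\ 2e_4.
\]
Label a vertex $\gamma$ by $r^{(\gamma,\gamma)/2}$ if $(\gamma,\gamma)\ne0$, and by $-1$ otherwise. Label the edge between $\gamma$ and $\gamma'$ by $r^{(\gamma,\gamma')}$. This is a diagram of type $\mathfrak{osp}(4|4)$, which has a finite root system for transcendental $r$ \cite[Table 3]{H}.

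Put $\lambda_1=(s_1+s_2)/2$, and $\lambda_j=(a-b,\gamma_j)/2$ for $j=2,3$. These are integers. Let $M=\left(\begin{smallmatrix}-r&1\\0&-r^{-1}\end{smallmatrix}\right)$. On $V_1=\ku^2$, let $g_1$ act by $-M^{\lambda_1}$, and $g_j$ by $M^{\lambda_j}$ for $j=2,3$. Let $g_1$ act on the point $j$ by $(-r)^{-\lambda_j}r^{(a,\gamma_j)}$. Give the points $2,3$ the labels and the edge of $\gamma_2,\gamma_3$.

For transcendental $r$, the eigenlines of $M$ play the roles of $a$ and $b$, and $V$ has the diagram above. At $r=-1$ we have $M=\exp\ep$, and $V$ is of the form \eqref{eq:mild}. The three sign sequences give the three columns of Table \ref{tab}. The two choices of $\gamma_3$ give its last two rows.
\end{proof}

\section{Classical braidings}\label{s:classical}

\subsection{The setting}
Let $V$ be classical. After a twist, $V$ is a super vector space, and $q_{ij}$ is the sign of the flip $\tau$. Put $\h=\ta\oplus\fa$. Let $\widetilde\g$ be the Lie superalgebra generated by $V^*\oplus\h\oplus V$ with the following relations: $\h$ is abelian, $\ta$ acts through the grading, $\fa$ acts on $V$ and $V^*$ in the given way, and
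\begin{equation}\label{eq:rel}
[x,y]=\delta_{ij}\Big(y(x)N_i+\sum_ky(N_kx)h_k\Big),\qquad x\in V_i,\ y\in V_j^*.
\end{equation}
Let $\g=\g(V)=\n_-\oplus\h\oplus\n$ be its quotient by the largest graded ideal meeting $V^*\oplus\h\oplus V$ trivially.

The pairing $(h_j,N_k)=\delta_{jk}$, $(x,y)=y(x)$, with $\ta$ and $\fa$ isotropic, extends to a non-degenerate invariant form on $\g$; see \cite[\S1.2]{K}. Conversely, any graded quotient of $\widetilde\g$ carrying such a form equals $\g$. By invariance,
\begin{equation}\label{eq:bracket}
[x,y]=(x,y)N_\beta+\sum_k(N_kx,y)h_k,\qquad x\in\g_\beta,\ y\in\g_{-\beta}.
\end{equation}
For instance, in Theorem \ref{th:takiff} the algebra $\n$ is the positive part of the semisimple Lie algebra, tensored with $\ku[\ep]$.

Pairing with $\n_-$ and using \eqref{eq:rel}, we get isomorphisms of $\fa$-modules
\begin{equation}\label{eq:low}
\g_{\al_i+\al_j}\simeq\im T_{ij}\quad(i\ne j),\qquad\g_{2\al_i}\simeq T_{ii}(S^2V_i)\quad(i\text{ odd}).
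\end{equation}
If $i$ is odd, $N_i|_{V_i}=0$ and $j\ne i$, the same computation gives
\begin{equation}\label{eq:low2}
\g_{2\al_i+\al_j}\simeq(N_j\ot1\ot1+1\ot1\ot N_i)(1\ot N_j\ot1+1\ot1\ot N_i)(\Lambda^2V_i\ot V_j).
\end{equation}

\subsection{The Hilbert series}
Let $F$ also denote the filtration of $\n$ induced by $(\fa^mV)_m$.

\begin{theorem}\label{th:hilbert}
If $V$ is classical, then $\gr\B(V)\simeq U(\gr\n)$ up to a twist. Consequently $\GK\B(V)$ equals $\dim\n_{\bar0}$ if $\dim\n<\infty$, and is infinite otherwise.
\end{theorem}

\begin{proof}
Let $\mathcal C$ be the category of $\Z^I$-graded super $\fa$-modules. On $X_\beta\ot Y_\gamma$, put $R=1\ot N_\beta$ and $t=1\ot N_\beta+N_\gamma\ot1$. Then $t$ is an infinitesimal braiding of $\mathcal C$.

Let $\mu$ be the bracket of $\n$, and $\delta$ the cobracket dual to the bracket of $\n_-$. It vanishes on $V$. It is injective in total degree at least $2$, since $V^*$ generates $\n_-$. Expanding $([x,x'],[y,y'])$ by invariance and using \eqref{eq:bracket}, we get
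\begin{equation}\label{eq:cocycle}
\delta[x,x']=x\cdot\delta(x')-(-1)^{|x||x'|}x'\cdot\delta(x)+\kappa\,t(1-\tau)(x\ot x').
\end{equation}
Here $\kappa\ne0$ is a constant, which can be adjusted by rescaling $\delta$. Thus $\n$ is a Lie bialgebra in the infinitesimally braided category $\mathcal C$.

We use the quantization of such Lie bialgebras in \cite[\S5]{S}; see also \cite{SV}. It makes $U(\n)[[\hbar]]$ a Hopf algebra in $\mathcal C$ with braiding $\tau e^{\hbar t/2}$ and associator $\Phi(\hbar t_{12},\hbar t_{23})$, and reduces to $U(\n)$ modulo $\hbar$. Identify $U(\n)$ with $S(\n)$. By construction, the coefficient of $\hbar^m$ in each structure map is a universal expression in $\mu$, permutations, and exactly $m$ factors $\delta$ or $t$. When $t=0$, one has $\Delta-\Delta^{\rm op}\equiv\hbar\delta$ modulo $\hbar^2$ on $\n$ \cite[Theorem 2]{S}. In our case the associator is trivial, because the $t_{ij}$ commute.

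\emph{Specialization and generation.} The bracket preserves $F$, and $t$ raises it by one. So does $\delta$, by \eqref{eq:cocycle} and induction. The filtration is finite in each degree. Hence we may set $\hbar=1$, obtaining a graded Hopf algebra $H$ with braiding $\tau e^{t/2}$ and $\gr_FH=U(\gr\n)$. In particular $H$ is generated by $V$, and its filtration is the one induced from $V$.

\emph{Primitive elements.} Define another filtration of $\n$ recursively. Put $F'^mV=\fa^mV$, and $F'^m\n_\beta=\n_\beta\cap\delta^{-1}F'^m(\n\ot\n)$ in total degree at least $2$. It is finite in each degree. The map $\delta$ preserves it, and $\gr_{F'}\delta$ is injective in total degree at least $2$. The map $t$ raises it by one, and so does $\mu$, by \eqref{eq:cocycle} and induction.

Therefore $\gr_{F'}H$ is given by the universal formulas with $\mu=t=0$. Its coproduct is $\sum_m\Delta_m$, where $\Delta_m$ raises the polynomial degree by $m$ and $\Delta_0$ is the usual coproduct of a symmetric algebra. Let $p=\sum_mp_m\neq0$ be a primitive element of total degree at least $2$, decomposed by polynomial degree. Its lowest term is primitive for $\Delta_0$, so $p_1\ne0$. The antisymmetric part of the component of bidegree $(1,1)$ of $\Delta(p)$ is then $(\gr_{F'}\delta)(p_1)\ne0$, a contradiction. So $\gr_{F'}H$, and hence $H$, has no such primitive elements.

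Thus $H$ is the Nichols algebra of $(V,\tau e^{t/2})$. The twist $e^{R/2}$ identifies this braiding with $\tau e^R$, which is \eqref{eq:datum}, and is trivial on $\gr_F$. This proves the first claim.

If $\dim\n=\infty$, then $\n$ is non-zero in every total degree. The Hilbert series of $U(\n)$ then dominates $\prod_{d\ge1}(1+z^d)$, which does not have polynomial growth. If $\dim\n<\infty$, apply the PBW theorem.
\end{proof}

\subsection{Splitting off the short vertices}
\begin{prop}\label{pr:copies}
Let $V$ be weak, with $T_{ij}=0$ whenever $i$ is long and $j$ is short. Let $X'$ be the datum formed by the long vertices and the copies of all the points, where a copy of $k$ acts on the long vertices by $N_k$. Then $\B(V)\simeq\B(X')\#\B(W)$. Moreover, $\GK\B(V)<\infty$ if and only if $\s$ and all the $L_k$ are finite-dimensional and $\GK\B(X')<\infty$.
\end{prop}

\begin{proof}
In \eqref{eq:split}, $K^1$ is the sum of the long $V_i$ and of the spaces $K_k=\ad_c\B(W)(x_k)$, where $x_k$ spans the point $k$. The module $K_k$ does not depend on the labels of the points or on the edges between them. To study it we may therefore assume that $V$ is classical, with even points.

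Let $\g_W\subset\g$ be generated by $W^*\oplus\h\oplus W$. Consider $\s\ltimes\s^*$, where $\s^*$ is the graded dual, and identify $\ta^*=\fa$. This algebra satisfies \eqref{eq:rel} and has a non-degenerate invariant form. It is generated in degrees $0,\pm\al_i$, by the minimality of $\s$. Hence $\g_W=\s\ltimes\s^*$. In particular, by Theorem \ref{th:hilbert}, $\GK\B(W)<\infty$ if and only if $\dim\s<\infty$.

The $\g_W$-module generated by $x_k$ is simple, because its dual is generated by $V_k^*$. The ideal $\s^*$ has degree zero part $\fa$, which kills $x_k$. So $\s^*$ acts trivially, and this module is $L_k$.

By Theorem \ref{th:hilbert} and \eqref{eq:split}, $K_k$ and $L_k$ have the same graded dimension. Since $Z\subset\s^*$ kills $L_k$, the space $L_k$ embeds in $U(\n/F^1\n)=\B(V)/F^1$, and it is the image of $K_k$ there. Hence $K_k\cap F^1=0$. It follows that $K_k$ is killed by $\fa$ and by the ideal $J$ of $\B(W)$ generated by $Z$.

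Return to the original labels. Let $z\in K_k$ be homogeneous of degree $g_z\in\Gamma$. We claim that its coaction is $g_z\ot z$ modulo $(J\#\ku\Gamma)\ot K_k$. This holds for $x_k$. Suppose it holds for $z$, and let $w\in W$ be homogeneous. Modulo $J$, the coaction on $\ad_cw(z)$ is
\[
g_wg_z\ot\ad_cw(z)+(1-\qt)\,wg_z\ot z,
\]
where $\qt$ is the scalar between the degrees of $w$ and $z$. Since $V$ is weak, $\qt=1$, and the claim follows.

As $J$ kills $K^1$, the braiding of $K^1$ is $c(z\ot z')=g_zz'\ot z$. This is the braiding of $X'$.

Finally, if $\dim L_k=\infty$, then $K_k$ is of diagonal type and has a non-zero vector in each total degree. The ordered products of distinct such vectors are linearly independent, so $\GK\B(V)=\infty$. The last claim now follows by multiplying Hilbert series.
\end{proof}

\subsection{Vertices of the extended diagram}
\begin{lemma}\label{le:extra}
Let $V$ be any datum, $J\subset I$ and $k\notin J$. Assume that $q_{jj}=\pm1$ for $j\in J$, and that $\qt_{ij}=1$ for distinct $i,j\in J\cup\{k\}$. Let $\n'$ be the Lie superalgebra of the datum on $J\cup\{k\}$ with $q_{kk}$ replaced by $1$. Then for $\beta\in\N_0^J$, the extended diagram of $V$ has at least $\dim\n'_{\al_k+\beta}$ vertices of degree $\al_k+\beta$.
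\end{lemma}

\begin{proof}
Let $V_J=\bigoplus_{j\in J}V_j$. In $\gr\B(V)$, the iterated braided commutators of $\gr V_J$ with $\gr V_k$ are primitive, since the square of the braiding is trivial at each step. They span the part of degree one in $\al_k$ of the coinvariants of $\gr\B(V_J\oplus V_k)$ over $\gr\B(V_J)$. The graded dimension of this part does not depend on $q_{kk}$, and Theorem \ref{th:hilbert} computes it.
\end{proof}

\section{Finite-dimensional Lie superalgebras}\label{s:lie}

\subsection{The setting}
Until the end of \S\ref{ss:long}, $V$ is classical and $\dim\g<\infty$. By Theorem \ref{th:hilbert}, Proposition \ref{pr:small} applies.

\begin{lemma}\label{le:real}
\begin{enumerate}
\item Let $\beta$ be an even root with $\fa\g_\beta\ne0$; we call such a root \emph{real}. Then $\dim\g_\beta=2$ and $N_\gamma|_{\g_\beta}=\beta^\vee(\gamma)\ep_\beta$, where $\ep_\beta\neq0$ and $\beta^\vee$ is a linear form with $\beta^\vee(\beta)=2$. The real roots are the roots of a Levi subalgebra of $\g_{\bar0}$, with coroots $\beta^\vee$.
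\item Let $\beta_1,\dots,\beta_m$ be linearly independent positive roots whose differences are not roots. The spaces $\g_{\beta_a}$, with the operators $N_{\beta_a}$, form a classical datum $V'$. The positive part of $\g(V')$ is a subquotient of $\n$.
\item Let $\gamma$ be an odd positive root with $\dim\g_\gamma=2$ and $N_\gamma|_{\g_\gamma}\ne0$. Then $2\gamma$ is real, and $N_\nu=(2\gamma)^\vee(\nu)N_\gamma$ on $\g_\gamma$ for all $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a Levi subalgebra $\mathfrak l$ of $\g_{\bar0}$ stable under $\ta$. Its degree zero part is abelian, hence a Cartan subalgebra. Each element of $\h$ has a single eigenvalue on $\g_\beta$. So the root spaces of $\mathfrak l$ are the non-zero $\mathfrak l\cap\g_\beta$.

If $x\in\g_\beta$ or $y\in\g_{-\beta}$ lies in the radical, then $[x,y]$ acts nilpotently on $\g$. By \eqref{eq:bracket}, $(N_\gamma x,y)=0$ for all $\gamma$. Thus $\fa\g_\beta\ne0$ exactly when $\beta$ is a root of $\mathfrak l$. In that case take an $\mathfrak{sl}_2$-triple $(e,h,f)$ for $\beta$, and let $\beta^\vee$ be the component of $h$ in $\ta$. Then the form $(N_\gamma x,y)$ is $\beta^\vee(\gamma)$ times a fixed form of rank one. Finally, $\ad f$ embeds $\g_\beta$ in the span of $\beta^\vee$ and $N_\beta$, so $\dim\g_\beta=2$.

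(b) By \eqref{eq:bracket}, the brackets $[\g_{\beta_a},\g_{-\beta_b}]$ act on the $\g_{\pm\beta_c}$ as in $\g(V')$. So the relations among the $\g_{\beta_a}$ span an ideal stable under the lowering operators, and they hold in $\g(V')$.

(c) follows from (a), (b) and \eqref{eq:low}.
\end{proof}

We use the usual consequences of (a). If $\beta$ is real and $\gamma$ is a root, then $\beta^\vee(\gamma)\in\Z$, and $\g_{\gamma-m\beta}\ne0$ for $0\le m\le\beta^\vee(\gamma)$. If $\gamma$ is also real, then $\beta^\vee(\gamma)$ and $\gamma^\vee(\beta)$ have the same sign. For a block $j$, let $\al_j^\vee$ be the coroot of $\al_j$ or of $2\al_j$, according to the parity. Then $\al_j^\vee(\al_i)\le0$ for $i\ne j$.

\subsection{Two vertices}
\begin{lemma}\label{le:two}
Let $i\neq j$ with $T_{ij}\ne0$. Put $A=N_j|_{V_i}$ and $B=N_i|_{V_j}$.
\begin{enumerate}
\item If $j$ is a block, then $B\ne0$, that is, $\al_j^\vee(\al_i)<0$.
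\item If $i$ is pale and $j$ is odd and thick, then $A\ne0$, $B\ne0$ and $\dim V_i=\dim V_j=2$.
\item If $i$ is pale, $j$ is a point and $\fa AV_i\ne0$, then $\rk A=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise the reflection attached to $j$ sends the root $\al_i+\al_j$ to $\al_i-\al_j$, which is not a root.

(b) Suppose that $A=0$. Then $\g_{\al_i+\al_j}\simeq V_i\ot BV_j$, and $\fa$ acts non-trivially on it because $i$ is thick. So $\al_i+\al_j$ is real and $BV_j$ is a line. But then $N_i+N_j$ acts on this space by zero, a contradiction. If $B=0$, then $j$ is pale by (a), and the symmetric argument applies.

So $A,B\ne0$. Then $N_i$ acts non-trivially on $\im T_{ij}$, since $(1\ot B)T_{ij}=A\ot B+1\ot B^2\neq0$. Hence $\rk T_{ij}=2$, which forces $\dim V_i=\dim V_j=2$.

(c) Put $Y=AV_i$. By \eqref{eq:low} and \eqref{eq:low2}, $\g_{\al_i+\al_j}\simeq Y$ and $\g_{2\al_i+\al_j}\simeq\Lambda^2Y$. One of these spaces is even. If $\dim Y\ge3$, both have dimension at least $3$ and a non-trivial action of $\fa$. This contradicts Lemma \ref{le:real}(a).
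\end{proof}

\begin{lemma}\label{le:big}
Let $i$ be pale with $\dim V_i>2$, and let $j$ be thick with $A=N_j|_{V_i}\ne0$. Then $j$ is an even block, $AN_\gamma=0$ for all $\gamma$, and one of the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item $\rk A=1$, and $N_\gamma(\ker A)\subset\im A$ for all $\gamma$.
\item $A$ has Jordan type $(2,2)$, and $N_l|_{V_i}=0$ for every thick $l\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{le:two}, $j$ is an even block. On $V_j=\ku[\ep]$ we may write $N_j=2\ep$ and $N_i=-G\ep$, with $G\ge1$. On $\Lambda^2V_i$ put $P=A\ot A$ and $D=A\ot1+1\ot A$. Let $\beta=2\al_i+\al_j$. By \eqref{eq:low2}, $\g_\beta$ is the image of $P-G\ep D$ on $\Lambda^2V_i\ot\ku[\ep]$.

Suppose that $\rk A=1$. Then $P=0$ and $\g_\beta\simeq\ker A/\im A\ne0$. Both $N_i$ and $N_j$ kill this space, so $\beta$ is not real and $\fa$ kills it too. This is (i). Also $AN_\gamma=0$, since $N_\gamma$ is nilpotent and commutes with $A$.

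Suppose that $\rk A\ge2$. Then $P\ne0$, so $N_i$ acts non-trivially on $\g_\beta$, and $\beta$ is real. Choose $w$ with $Pw\ne0$. Then $w'=(P-G\ep D)w$ and $\ep Pw$ form a basis of $\g_\beta$. It follows that $\rk P=1$, so $\rk A=2$, and that $D(\ker P)\subset\im P$. Applying this to $u\wedge v$ with $v\in\ker A$, we get $\ker A\subset\im A$.

So $A$ has type $(3)$ or $(2,2)$. Accordingly $D^2=\kappa P$, with $\kappa=1$ or $2$. We compute
\[
N_iw'=-G\,\ep Pw,\qquad N_jw'=(2-\kappa G)\,\ep Pw.
\]
Hence
\[
\beta^\vee(\al_j)=\frac{2(\kappa G-2)}{(\kappa+2)G-2},\qquad\al_j^\vee(\beta)=2-2G.
\]
These numbers have the same sign only for $\kappa=2$, $G=1$. In that case $\beta^\vee(\al_j)=0$ and $\beta^\vee(\al_i)=1$. For $k\ne i,j$, the difference $\al_k-\al_j$ is not a root. Therefore
\begin{equation}\label{eq:minus2}
\text{if }2\al_i+\al_k\text{ is a root, then }\beta^\vee(\al_k)\le-2.
\end{equation}

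Let $l\ne j$ be thick with $N_l|_{V_i}\ne0$. By what we have shown, $l$ is an even block and $2\al_i+\al_l$ is a root. Then both $\beta^\vee(\al_l)$ and $\al_l^\vee(\beta)$ are at most $-2$. This is impossible for non-proportional roots, and (ii) follows.

It remains to exclude a point $k$ with $AN_k\ne0$. View $V_i$ as a free module of rank two over $\ku[A]$. Then $N_k=m_0+Am_1$, with $2\times2$ matrices $m_0\ne0$ and $m_1$. Put $\sigma=\tr m_1$, and write $N_k|_{V_j}=-G_k\ep$ with $G_k\ge0$. Then
\[
N_kw'=-(G_k+\sigma)\,\ep Pw,\qquad\text{so}\qquad\beta^\vee(\al_k)=(G_k+\sigma)/2.
\]
By Lemma \ref{le:two}(c), $Y=N_kV_i$ is a plane. So $2\al_i+\al_k$ is a root, and $\sigma$ is an integer with $\sigma\le-4$ by \eqref{eq:minus2}.

Moreover $N_k$ has determinant zero over $\ku[A]$, so $N_k^2=\sigma AN_k$. Thus on $Y\simeq\g_{\al_i+\al_k}$ we have $N_j=A\ne0$, $N_k=\sigma A$ and $N_i=0$. By Lemma \ref{le:real}, $\al_i+\al_k$ or its double is real. Its coroot takes the value $2/\sigma$ or $1/\sigma$ at $\al_j$. This is not an integer, a contradiction.
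\end{proof}

\begin{lemma}\label{le:decomp}
As a module over the $N_j$ with $j$ thick, every $V_i$ is a direct sum of indecomposables of dimension at most $2$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:big}, we need only exclude a pale $V_i$ on which two even blocks $j,j'$ act by non-proportional operators $A,A'$ of rank one. By (i), these operators have the same kernel or the same image, and their products vanish. So we may pass to the vertices $j,i,j'$ and to a three-dimensional summand of $V_i$. All three vertices are then short, and $\{\dim U_i,\dim Z_i\}=\{1,2\}$.

For every $c\in\ku$, the space $V_i$ has a two-dimensional subquotient on which $A=\ep$ and $A'=c\ep$. This gives finite-dimensional contragredient superalgebras of rank three, with odd row $(1,0,c)$. By \cite[\S2.5]{K}, for almost all $c$ they are of type $D(2,1;\al)$. Hence $j$ and $j'$ are not joined, and $\beta=\al_j+2\al_i+\al_{j'}$ is real, with $\beta^\vee(\al_i)=1$.

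The quotient $\s$ of $\g$ is a module over the $\mathfrak{sl}_2$ of $\beta$. Let $e_j,e_{j'}$ span $U_j,U_{j'}$. Then
\[
\dim Z_i=\dim\s_{-\al_i}=\dim\s_{\beta-\al_i}=\dim[e_j,[e_{j'},U_i]]\le\dim U_i.
\]
By symmetry $\dim U_i\le\dim Z_i$, a contradiction.
\end{proof}

\subsection{Long vertices}\label{ss:long}
\begin{lemma}\label{le:long}
\begin{enumerate}
\item If $i$ is long, then $i$ is pale and $T_{ij}=0$ for every thick $j$.
\item For each active point $a$, the operator $N_a$ is non-zero on exactly one long vertex and has rank two there.
\item The contragredient superalgebra with matrix $((a,b))$, indexed by the active points with reversed parities, is finite-dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_aN_b\ne0$ on $V_i$, where possibly $a=b$. Then $\dim V_i>2$, so $i$ is pale. By Lemma \ref{le:big}, $a$ and $b$ are points. By Lemma \ref{le:two}(c), $Y_a=N_aV_i$ and $Y_b=N_bV_i$ are planes. They are the root spaces of $\beta_a=\al_i+\al_a$ and $\beta_b=\al_i+\al_b$. By Lemma \ref{le:big}, they are killed by $N_j$ for every thick $j$.

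(a) If $N_a^2\ne0$ on $V_i$, then $\beta_a$ or $2\beta_a$ is real; similarly for $b$. Otherwise $\beta_a$ and $\beta_b$ are odd, by Lemma \ref{le:real}(a). In that case $\beta_a+\beta_b$ is real, by Lemma \ref{le:real}(b) and \eqref{eq:low}.

In each case we get a real root $\gamma$ whose root space is a subquotient of a tensor product of copies of $Y_a$ and $Y_b$. Thus $\gamma^\vee(\al_j)=0$ for every thick $j$. If $j$ is a block, then $\al_j^\vee(\gamma)=0$. As $\al_j^\vee$ is non-positive on $\al_i,\al_a,\al_b$, we get $\al_j^\vee(\al_i)=0$. So $T_{ij}=0$ by Lemma \ref{le:two}(a). If $j$ is pale, apply Lemma \ref{le:two}(b).

(b) Suppose that $N_a\ne0$ on another long vertex $i'$. Consider the datum given by Lemma \ref{le:real}(b) for $\beta_a,\beta_b,\al_{i'}$. In it, $Y_a$ is thick and acts non-trivially on a pale summand of $V_{i'}$, while $N_{i'}$ kills $Y_a$. This contradicts Lemma \ref{le:two}(a) or (b).

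(c) Apply Lemma \ref{le:real}(b) to all the roots $\beta_a$. All vertices of the resulting datum are short, and its superalgebra $\s$ is contragredient with matrix $((a,b))$.
\end{proof}

\subsection{Long vertices and points}
We now prove a converse.

\begin{prop}\label{pr:model}
Let $V$ be a classical datum whose thick vertices $i$ are odd and have $N_i=0$. If the conclusions {\rm(b)} and {\rm(c)} of Lemma \ref{le:long} hold, then $\dim\g<\infty$.
\end{prop}

\begin{proof}
For a point $k$, let $x_k$ span $V_k$, and let $y_k\in V_k^*$ be dual to it. Suppose that there is a homomorphism $\rho$ from $\widetilde\g$ to a finite-dimensional Lie superalgebra, with $\rho(x_k)\ne0$. The image $J$ of $\ker\rho$ in $\g$ is a graded ideal of finite codimension, and $J_{\al_k}=0$. So $J^\perp$ is a finite-dimensional ideal containing $y_k$.

The $V_i^*$ with $i$ thick generate an abelian subalgebra. Hence, if such a $\rho$ exists for every point, then $\dim\n_-<\infty$ and we are done. In the two constructions below, the generators not mentioned are sent to zero.

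\emph{Case 1: $k$ is not active.} Let $M=\Lambda(N_kV)$, with parity shifted by that of $k$, and map to $\mathfrak{gl}(M)\ltimes M$. For thick $i$, let $x\in V_i$ act by multiplication by $N_kx$. Let $y\in V_i^*$ act by contraction, and $h_i$ by the degree in $N_kV_i$. Send $h_k$ to the identity and $x_k$ to $1\in M$. The relations hold, because $N_kN_l=0$ for all $l$.

\emph{Case 2: $k$ belongs to a class $S$ of active points.} Let $V_i$ be the long vertex of $S$. Write $E_S(x)=u(x)v$, with $u\in V_i^*$ and $v\in V_i$. For $a\in S$ there are $z_a\in V_i$ and $\varphi_a\in V_i^*$ such that, on $V_i$,
\[
N_ax=u(x)z_a+\varphi_a(x)v,\qquad u(v)=u(z_a)=\varphi_a(v)=0,\qquad\varphi_b(z_a)=(a,b).
\]
Let $\mathfrak k$ be the contragredient superalgebra of $S$, with generators $e_a,f_a$. For $\psi\colon S\to\ku$, let $d_\psi$ be the derivation of $\mathfrak k$ that multiplies $e_a$ by $\psi(a)$ and $f_a$ by $-\psi(a)$. We map $\widetilde\g$ to the derivations of $\Lambda(\xi,\eta)\ot\mathfrak k$. For $x\in V_i$, $y\in V_i^*$ and $a\in S$, set
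\begin{align*}
x&\mapsto u(x)\partial_\eta+\xi\,d_{\varphi_\bullet(x)},&
x_a&\mapsto\ad(\eta e_a),&
h_a&\mapsto d_{\delta_{a\bullet}},\\
y&\mapsto y(v)\partial_\xi+\eta\,d_{y(z_\bullet)},&
y_a&\mapsto\pm\ad(\xi f_a),&
N_a&\mapsto\xi\eta\,d_{(a,\bullet)},
\end{align*}
and $h_i\mapsto\xi\partial_\xi-\eta\partial_\eta+d_1$. The sign is chosen so that $[\rho x_a,\rho y_a]=\rho N_a$. We have
\begin{gather*}
[\rho x,\rho y]=u(x)d_{y(z_\bullet)}+y(v)d_{\varphi_\bullet(x)}=\sum_{a\in S}y(N_ax)\rho h_a,\\
[\rho N_a,\rho x]=u(x)\xi\,d_{(a,\bullet)}=\rho(N_ax),\\
[\rho N_a,\rho y]=-y(v)\eta\,d_{(a,\bullet)}=-\rho(y\circ N_a).
\end{gather*}
If $l\notin S$, then $N_aN_l=0$, so $\rho(N_lx)=\rho(y\circ N_l)=0$. The remaining relations follow from $\xi^2=\eta^2=0$ and the grading. Finally $\rho(x_k)\ne0$.
\end{proof}

\section{Weak interaction}\label{s:weak}

\subsection{Proof of Theorem \ref{th:weak}}
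Let $V^{\rm cl}$ be the sum of the classical vertices. Assume first that $\GK\B(V)<\infty$.

We claim that if $k$ is a non-classical point and $i$ is odd and thick, then $N_k|_{V_i}=0$. Otherwise, by Lemma \ref{le:extra} and \eqref{eq:low}, the extended diagram has vertices of degrees $\al_k$ and $\al_k+\al_i$. They have labels $q_{kk}$ and $-q_{kk}$, and the scalar between them is $q_{kk}^2$. By (H2), $q_{kk}=\pm1$. As $k$ is not classical, $\qt_{kl}\ne1$ for some $l\neq k$. Both vertices are then joined to $l$, and one of them has label $1$. This contradicts (H1).

The even thick vertices are blocks of dimension $2$, by Proposition \ref{pr:small}. So $V$ and $V^{\rm cl}$ have the same thick vertices and the same long ones. Condition (c) follows from the claim and Lemma \ref{le:long}(a).

Now let $V$ be any weak datum satisfying (c). Proposition \ref{pr:copies} applies. The datum $X'$ is the disjoint union of $\D$ and of a classical datum $X''$, formed by the long vertices and the copies of the classical points. Thus $\GK\B(V)<\infty$ if and only if (a) and (b) hold and $\dim\g(X'')<\infty$. By Lemma \ref{le:long} and Proposition \ref{pr:model}, the last condition is equivalent to (d).

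This proves the theorem. Comparing Hilbert series, we also get
\begin{equation}\label{eq:gk}
\GK\B(V)=\dim\n(V^{\rm cl})_{\bar0}+\GK\B(\D).
\end{equation}
\qed

\subsection{Proof of Proposition \ref{pr:explicit}}
Suppose that (i) holds, and regard $W$ as a datum with vertices $W_m$. Its thick vertices are short, and its superalgebra is $\g(\bA)$, up to the Cartan part. Its points are classical. By Proposition \ref{pr:copies}, applied to $W$, we have $\GK\B(W)<\infty$ if and only if $\g(\bA)$ and the modules in (iii) are finite-dimensional. On the other hand, $\GK\B(W)<\infty$ if and only if $\dim\s<\infty$.

It remains to see that $\GK\B(V)<\infty$ implies (i) and the absence of zero rows. The first is Lemma \ref{le:decomp}. For the second, let $\dim W_m=2$, and let $j$ be a short vertex acting non-trivially on $W_m$. Either $j$ is a block, or Lemma \ref{le:two} applies. In both cases $V_j$ is itself one of the two-dimensional summands. \qed

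\begin{remark}\label{rem:decide}
Suppose that $\s$ and $L_k$ are finite-dimensional, and let $M$ be a simple graded $\s_{\bar0}$-submodule of $L_k$. Then $L_k$ is a quotient of $\Lambda(\s_{\bar1})\ot M$. So the lowest weight of $M$ lies between $\al_k$ and $\al_k-\nu$, for some weight $\nu$ of $\Lambda(\s_{\bar1})$. Weyl's formula for a Levi subalgebra now bounds $\dim L_k$ in terms of $\s$ and $\al_k$ alone. Hence, once $\dim\s<\infty$, finitely many weight spaces decide whether $\dim L_k<\infty$.
\end{remark}

\subsection{Proof of Corollaries \ref{co:blocks} and \ref{co:domain}}
In Corollary \ref{co:blocks}, the case that is not weak is Theorem \ref{th:mild}, proved below. In the weak case all blocks are short, and $\s$ is contragredient with diagonal entries $2$. By \cite{K,HoS}, it is finite-dimensional exactly when (a) holds. The module $L_k$ is then finite-dimensional exactly when its lowest weight is antidominant, which is (b). The formula for $\GK$ follows from Proposition \ref{pr:copies}, since the positive part of $\s\ltimes\s^*$ has twice the dimension of that of $\s$. This also completes the proof of Theorem \ref{th:takiff}.

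Suppose now that $\B(V)$ is a domain of finite $\GK$. No label is a root of unity other than $1$, since such a label gives a nilpotent element. By Proposition \ref{pr:small} and (H1), $V$ is weak and its thick vertices are even blocks. By (H1), the label of a non-classical point is not a root of unity. By (H2), such a point has only one copy, so it is not joined to any block. As $V$ is connected, there is no such point, and Corollary \ref{co:blocks} gives the stated conditions.

Conversely, under these conditions $\gr\B(V)$ is a twist of the enveloping algebra of a Lie algebra. So $\B(V)$ is a domain. \qed

\section{Mild interaction}\label{s:mild}

\subsection{The setting}
By Proposition \ref{pr:exc}, only the necessity in Theorem \ref{th:mild} remains. Let $V$ be connected and not weak, with $\GK\B(V)<\infty$. All neighbours below are taken in the extended diagram.

By Proposition \ref{pr:small}, thick vertices have labels $\pm1$. So there are a thick vertex $1$ and a vertex $2$ with $r=\qt_{12}\ne1$. By (H1), $q_{11}=-1$. Since $\dim V_1\ge2$, (H3) shows that $2$ is a point and that $\qt_{1k}=1$ for $k\ne1,2$. We call such a $k$ \emph{linked} if $T_{1k}\ne0$.

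\subsection{Proof of Theorem \ref{th:mild}}
\begin{step}\label{st:1}
\emph{Let $k$ be linked. Then $\dim V_1=2$, $r=q_{22}=-1$, and $k$ is a point with $q_{kk}=\qt_{2k}=\pm1$. No other vertex is linked, and $\qt_{2l}=\qt_{kl}=1$ for $l\ne1,2,k$.}
\end{step}

By Lemma \ref{le:extra}, there are $\dim V_k$ vertices of degree $\al_k$ and at least $\rk T_{1k}$ vertices of degree $\al_1+\al_k$. Their labels are $q_{kk}$ and $-q_{kk}$, and the scalar between the two families is $q_{kk}^2$. By (H2), $q_{kk}=\pm1$.

The family with label $1$ is isolated. Hence $\qt_{kl}=1$ for $l\ne1,2,k$, and the other family is joined to $2$ by $r^{\pm1}$. The vertices coming from $V_1$ are also neighbours of $2$. By (H3), $\dim V_1=2$, the family with label $-1$ has one element, and $2$ has no further neighbour. If $k$ were thick, both families would have at least two elements. So $k$ is a point. By (H4), $r=q_{22}=-1$, and it follows that $\qt_{2k}=q_{kk}$.

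\begin{step}\label{st:2}
\emph{In any case $\dim V_1=2$ and $r=q_{22}=-1$. Writing $N_j|_{V_1}=\lambda_j\ep$, we have $\lambda_1(\lambda_1+\lambda_2)=0$.}
\end{step}

Suppose that no vertex is linked. Then $N_1$ or $N_2$ is non-zero on $V_1$, so $r=q_{22}=-1$ by Proposition \ref{pr:small}(b). If $1$ is a block, then $\dim V_1=2$. If it is pale, reflect $V_1\oplus V_2$ at $2$ by Lemma \ref{le:refl}. This turns $V_1$ into a block, so again $\dim V_1=2$. The last claim is Proposition \ref{pr:small}(b).

\begin{step}\label{st:3}
\emph{Suppose that no vertex is linked and that $\qt_{23}\ne1$ for a third vertex $3$. Then $3$ is a point with $q_{33}=\qt_{23}=-1$, and $\qt_{2l}=\qt_{3l}=1$ for $l\ne1,2,3$.}
\end{step}

By (H3), $3$ is a point and $2$ has no further neighbour. By Step \ref{st:2}, $\lambda_2\ne0$. Take $V_1\oplus V_2\oplus V_3$, together with a common eigenvector in any given further $V_l$, and reflect at $2$.

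In the new datum, the scalar between $1$ and $3$ is $-\qt_{23}$. Since $1$ is still joined to $2$, (H3) gives $\qt_{23}=-1$. The scalars $q_{33}$, $\qt_{23}$ and $\qt_{3l}$ are then unchanged. The vertex $3$ now acts on $V_1$ by $\lambda_2\ep\ne0$, so it is linked. The claim follows from Step \ref{st:1}.

\medskip
From now on, $3$ denotes the linked vertex or the vertex of Step \ref{st:3}, if there is one. In that case $2$ already has three neighbours.

\begin{step}
\emph{There are no vertices other than $1$, $2$ and possibly $3$.}
\end{step}

Otherwise, by connectedness, some further vertex $m$ has $T_{m2}\ne0$ or $T_{m3}\ne0$. It is thick, and satisfies $T_{m1}=0$ and $\qt_{mj}=1$ for $j=1,2,3$. We apply Lemma \ref{le:extra} in three cases.

If $T_{m2}\ne0$, there is a vertex of degree $\al_m+\al_2$. It forms a $4$-cycle with $2$ and the two vertices of $V_1$.

If $T_{m3}\ne0$ and $q_{33}=-1$, a vertex of degree $\al_m+\al_3$ is a fourth neighbour of $2$.

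If $T_{m3}\ne0$ and $q_{33}=1$, then $3$ is linked, and we take $J=\{1,m\}$. For $x\in V_1$, $x'\in V_m$, $y\in V_1^*$ and $y'\in V_m^*$, relation \eqref{eq:rel} gives
\[
[y',[y,[x,[x',x_3]]]]=\pm\,y(N_3x)\,y'(N_3x')\,x_3.
\]
So there is a vertex of degree $\al_1+\al_m+\al_3$, and it is a fourth neighbour of $2$.

Each case contradicts (H3). Thus $V$ is of the form \eqref{eq:mild}.

\begin{step}
\emph{The vector $\lambda$ is in Table \ref{tab}.}
\end{step}

If $3$ is absent, this is Step \ref{st:2}. Assume that $3$ is present.

Suppose that $\lambda_1\ne0$, and normalize $\lambda=(1,-1,-G)$. Apply Proposition \ref{pr:copies} to $V_1\oplus V_3$. There $L_3$ is a finite-dimensional simple $\mathfrak{osp}(1|2)$-module. Hence $G\in\N_0$, and the weights of $L_3$ are $\al_3+m\al_1$ for $0\le m\le2G$. By Lemma \ref{le:extra}, these are degrees of vertices, and their scalars with $2$ are $(-1)^m\qt_{23}$. By (H3), at most one of them is joined to $2$. If $q_{33}=-1$, this gives $G=0$. If $q_{33}=1$, then $3$ is linked, so $G\neq0$, and we get $G=1$.

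Suppose that $\lambda_1=0\ne\lambda_2$. The reflection at $2$ changes $\lambda$ into $(\lambda_2,-\lambda_2,\lambda_2+\lambda_3)$ if $q_{33}=-1$, and into $(\lambda_2,-\lambda_2,\lambda_3)$ if $q_{33}=1$. In both cases, the previous paragraph gives $\lambda_3=-\lambda_2$.

The only remaining possibility is $\lambda=(0,0,1)$. \qed

\end{document}
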